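\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Singular and nodal sets of elliptic systems of arbitrary order with nonsmooth coefficients}
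\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study solutions $u$ of linear elliptic systems of any order $m$ whose leading coefficients are only Dini continuous. Our main interest is the singular set $\cS(u)$, where $u$ vanishes to order at least $m$. For scalar equations with smooth coefficients, Han, Hardt and Lin proved that $\cH^{n-2}(\cS(u))$ is finite near every point of finite vanishing order. Their argument needs more and more derivatives of the coefficients as the vanishing order grows. To our knowledge, finiteness has remained open for general higher order equations and systems whose coefficients have a fixed finite smoothness. We prove it, in the stronger Minkowski form, by extending the effective tangent map uniqueness and the covering argument of Naber and Valtorta to a setting with no frequency function. We treat nodal sets in the same way. We also obtain bounds of optimal order on small balls: at a point of vanishing order $d$, the upper density of the nodal set is at most $d$, and that of the singular set is at most $2(d-m+1)^2$. The last bound appears to be new even for second order equations with Lipschitz coefficients.
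\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the sets on which a solution of an elliptic system vanishes, when the order of the system is arbitrary and its coefficients are not smooth. Fix integers $n\ge2$, $m\ge1$ and $0\le\ell\le m$. We consider weak solutions $u\in H^\ell_{\rm loc}(B_2;\R^N)$, $B_2\subset\R^n$, of
\begin{equation}\label{e:system}
Lu=\sum_{|\alpha|\le\ell}\ \sum_{|\beta|\le m-\ell}\partial^\beta\big(A_{\alpha\beta}(x)\,\partial^\alpha u\big)=0 .
\end{equation}
The $A_{\alpha\beta}$ are measurable real $M\times N$ matrices, and those with $|\alpha|+|\beta|=m$ are called leading. We assume that
\begin{equation}\label{e:coeff}
\begin{aligned}
&|A_{\alpha\beta}|\le\lambda,\qquad
\Big|\sum_{|\alpha|+|\beta|=m}\xi^{\alpha+\beta}A_{\alpha\beta}(x)v\Big|\ge\lambda^{-1}|\xi|^m|v|\quad\text{for }\xi\in\R^n,\ v\in\R^N,\\
&|A_{\alpha\beta}(x)-A_{\alpha\beta}(y)|\le\omega(|x-y|)\quad\text{for the leading coefficients},
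\end{aligned}
\end{equation}
where $\omega$ is nondecreasing and $\int_0^1\omega(t)\,dt/t<\infty$. The choice $\ell=m$ gives nondivergence form and $\ell=m/2$ gives divergence form. Equations with complex coefficients and overdetermined systems are included.

Write $\norm f_{x,r}=(\fint_{B_r(x)}|f|^2)^{1/2}$. The vanishing order of $u$ at $x$ is
\[
\ord_xu=\min\Big\{d\in\{0,1,2,\dots\}:\ \limsup_{r\to0}r^{-d}\norm u_{x,r}>0\Big\},
\]
and it is $\infty$ if there is no such $d$. The nodal and singular sets are
\[
Z(u)=\{x:\ord_xu\ge1\},\qquad \cS(u)=\{x:\ord_xu\ge m\}.
\]
For continuous $u$ the first set is $\{u=0\}$. For $u\in C^{m-1}$ the second is $\{u=Du=\dots=D^{m-1}u=0\}$.

\subsection{Effective estimates}

We will control larger sets, which depend on a scale. Let $\cP_d$ be the space of $\R^N$-valued polynomials of degree at most $d$, and put
\[
e_d(x,r)=\min_{P\in\cP_d}\norm{u-P}_{x,r},\qquad q_d(x,r)=\frac{e_d(x,r)}{\norm u_{x,r}},
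\]
with $q_d=1$ if $u\equiv0$ on $B_r(x)$. Fix any $\gamma\in(0,1)$. In analogy with \cite{NV}, we define the effective nodal and singular sets by
\[
Z_r(u)=\{x\in B_1:q_0(x,r)>\gamma\},\qquad \cS_r(u)=\{x\in B_1:q_{m-1}(x,r)>\gamma\}.
\]
Thus, if $x\notin\cS_r(u)$, then on the whole ball $B_r(x)$ the solution is close to a nonzero polynomial of degree less than $m$.

\subsection{Background}

Some assumption on the solution is needed, since elliptic equations with smooth coefficients can have nontrivial solutions that vanish on open sets \cite{Pl}. The natural qualitative assumption is a finite vanishing order. Its quantitative form is the doubling condition
\begin{equation}\label{e:doubling}
0<\norm u_{x,2r}\le2^\Lambda\norm u_{x,r}\qquad\text{for }x\in B_1,\ 0<r\le\tfrac12 ,
\end{equation}
where $\Lambda\ge1$. For second order scalar equations with Lipschitz coefficients, a condition of this form follows from a bound on the frequency \cite{GL}.

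For smooth coefficients, local finiteness of $\cH^{n-2}(\cS(u))$ near points of finite order was proved in \cite{HHL1,HHHN} for second order equations, by B\"ar \cite{Ba} for first order systems, and by Han, Hardt and Lin \cite{HHL2} for scalar equations of higher order. These proofs rest on preparation theorems, and so the number of derivatives they require grows with the vanishing order. For equations of arbitrary order with H\"older coefficients, Han \cite{Ha} obtained polynomial expansions and used them to describe the structure and dimension of the nodal and singular sets. That description does not give finite measure.

For second order scalar equations, the smoothness assumption was removed by Naber and Valtorta \cite{NV}. For Lipschitz coefficients they proved Minkowski estimates with a constant $C^{\Lambda^2}$. Huang and Jiang \cite{HJ} reached H\"older coefficients under a doubling assumption; see also \cite{JW} for Dini coefficients and \cite{LS} for homogenization. The proof in \cite{NV} uses Almgren's frequency, the orthogonality of spherical harmonics, and the explicit form of harmonic polynomials in two variables. None of these is available for \eqref{e:system}. We know of no earlier proof that $\cH^{n-2}(\cS(u))$ is locally finite for general higher order equations or systems, even for coefficients of class $C^p$ with $p$ large but fixed.

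The expected growth of the second order bound is $\Lambda^2$, following Lin \cite{Lin}. Recent progress on this question \cite{SZ,Sharp} concerns harmonic functions.

\paragraph{Nodal sets.} For second order equations in nondivergence form with continuous leading coefficients, Hardt and Simon \cite{HS} proved that $\cH^{n-1}(Z(u)\cap B_r(x))\le Cd\,r^{n-1}$ for small $r$, where $d=\ord_xu$. Their argument uses that $u$ is $C^1$ and that a harmonic polynomial of one variable is affine. At order $m$, a solution in one variable can vanish to order $m-1$, while a solution of a divergence form equation has in general only $m/2$ derivatives.

\subsection{Main Results}

\paragraph{Main result for singular sets.} Our first theorem removes the smoothness assumption for every elliptic system.

\begin{theorem}\label{t:singular}
Let $u$ solve \eqref{e:system} with \eqref{e:coeff}, and assume \eqref{e:doubling}. There are $C$ and $r_0>0$, depending only on $n,m,M,N,\lambda,\omega,\gamma$ and $\Lambda$, such that
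\begin{align}
\Vol\big(B_r(\cS(u)\cup\cS_r(u))\cap B_{1/2}\big)&\le Cr^2&&\text{for }0<r\le\tfrac14,\label{e:mink_sing}\\
\cH^{n-2}\big(\cS(u)\cap B_r(x)\big)&\le C(n)\,\Lambda^2\,r^{n-2}&&\text{for }x\in B_{1/2},\ 0<r\le r_0.\label{e:haus_sing}
\end{align}
\end{theorem}

\begin{remark}
Critical sets are included. If $\dv(a\nabla f)+b\cdot\nabla f=0$, then $u=\nabla f$ solves the system $\partial_iu_j-\partial_ju_i=0$, $\dv(au)+b\cdot u=0$. This has the form \eqref{e:system} with $m=1$ and $\ell=0$, and $\cS(u)=\{\nabla f=0\}$.
\end{remark}

\paragraph{Main result for nodal sets.} The same proof gives the following.

\begin{theorem}\label{t:nodal}
Under the assumptions of Theorem \ref{t:singular},
\begin{align}
\Vol\big(B_r(Z(u)\cup Z_r(u))\cap B_{1/2}\big)&\le Cr&&\text{for }0<r\le\tfrac14,\label{e:mink_nod}\\
\cH^{n-1}\big(Z(u)\cap B_r(x)\big)&\le C(n)\,\Lambda\,r^{n-1}&&\text{for }x\in B_{1/2},\ 0<r\le r_0.\label{e:haus_nod}
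\end{align}
\end{theorem}

\begin{remark}
The constants $C$ and $r_0$ come from compactness and are not explicit. In general $r_0$ must depend on $\Lambda$. Otherwise \eqref{e:haus_nod} would imply the upper bound in Yau's conjecture, which fails for some smooth metrics \cite{OAI}. We do not claim that the Dini condition is the weakest possible.
\end{remark}

\paragraph{Points of finite order.} For local statements it is enough to know the vanishing order at one point. Let $v_k$ denote the volume of the unit ball of $\R^k$.

\begin{theorem}\label{t:local}
Let $u$ solve \eqref{e:system} with \eqref{e:coeff}, and suppose that $d=\ord_{x_0}u<\infty$ at some $x_0\in B_1$. Then there are $R,C>0$ such that \eqref{e:mink_sing} and \eqref{e:mink_nod} hold for $r\le R$, with $B_R(x_0)$ in place of $B_{1/2}$. Moreover,
\[
\limsup_{r\to0}\frac{\cH^{n-1}(Z(u)\cap B_r(x_0))}{v_{n-1}r^{n-1}}\le d,\qquad
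\limsup_{r\to0}\frac{\cH^{n-2}(\cS(u)\cap B_r(x_0))}{v_{n-2}r^{n-2}}\le2(d-m+1)_+^2 .
\]
\end{theorem}

\begin{remark}
The first bound is attained by $\operatorname{Re}(x_1+ix_2)^d$. The quadratic growth in the second cannot be improved. Indeed, the solid spherical harmonic in $\R^3$ of degree $d$ and order $l=\lfloor d/2\rfloor$ is singular along at least $l(d-l)$ lines through the origin.
\end{remark}

\paragraph{Application to elasticity.} Whenever strong unique continuation holds, Theorem \ref{t:local} applies at every point. As an example, consider the Lam\'e system
\begin{equation}\label{e:lame}
\dv\big(a(\nabla u+\nabla u^T)\big)+\nabla(b\dv u)=0,\qquad \inf a>0,\quad\inf(2a+b)>0 .
\end{equation}
If $a$ is Lipschitz and $b$ is bounded, then a nontrivial solution on a connected open set has finite order at every point \cite{LNUW}. Hence we have the following.

\begin{corollary}
Let $u\not\equiv0$ solve \eqref{e:lame} on a connected open set, with $a$ Lipschitz and $b$ H\"older continuous. Then $\{u=0\}$ has locally finite $\cH^{n-1}$ measure, and $\{u=\nabla u=0\}$ has locally finite $\cH^{n-2}$ measure.
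\end{corollary}

\section{Preliminaries and Outline of Proof}

\subsection{Conventions}

We treat the two sets together. Throughout, $(j,k)$ is one of the pairs
\[
(1,n-1)\quad\text{(the nodal case)},\qquad (m,n-2)\quad\text{(the singular case)}.
\]
We write
\[
Y(u)=\{x:\ord_xu\ge j\},\qquad Y_r(u)=Y(u)\cup\{x:q_{j-1}(x,r)>\gamma\},\qquad Y_0(u)=Y(u),
\]
and we give a point of order $d\ge j$ the weight
\[
w(d)=(d-j+1)^{n-k}.
\]
All balls lie in the domain of $u$ and have radius at most $1$. We abbreviate $\norm f=\norm f_{0,1}$. Constants may depend on $n,m,M,N,\lambda,\gamma$ and on the degree under consideration. They do not depend on $\omega$ unless we say so.

After adding $\lambda r$ to $\omega(r)$, we may assume that the lower order coefficients satisfy
\begin{equation}\label{e:lower}
r^{m-|\alpha|-|\beta|}|A_{\alpha\beta}|\le\omega(r)\qquad\text{for }0<r\le1 .
\end{equation}
The blow up
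\[
T_{x,R}u(y)=\frac{u(x+Ry)}{\norm u_{x,R}}
\]
then solves a system on $B_1$ that satisfies \eqref{e:coeff} and \eqref{e:lower} with modulus $\omega(R\,\cdot)$.

\subsection{Good Balls}

The following notion replaces an upper bound on the frequency. Put $\Omega(R)=\omega(R)+\int_0^R\omega(t)\,dt/t$.

\begin{definition}
Let $0<\delta<1$. A ball $B_R(x)$ is \emph{$(d,\delta)$-good} if $q_d(x,R)\le\delta$ and $\Omega(R)\le\delta$.
\end{definition}

When the degree $d$ is fixed, $P_{x,r}$ denotes the orthogonal projection of $u$ onto $\cP_d$ in $L^2(B_r(x))$. We expand it around $x$ as
\[
P_{x,r}(x+y)=\sum_{p=0}^dP^{(p)}_{x,r}(y),\qquad H_{x,r}:=P^{(d)}_{x,r},
\]
with $P^{(p)}_{x,r}$ homogeneous of degree $p$. By equivalence of norms, $\norm{P_{x,r}}_{x,r}$ is comparable to $\sum_pr^p\|P^{(p)}_{x,r}\|$. We will use repeatedly that the top degree part of a polynomial does not depend on the center of expansion.

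\subsection{Outline of Proof}

The proof of the Minkowski estimates follows the scheme of Naber and Valtorta \cite{NV}. They show that, as long as the frequency stays pinched at $d$, the solution stays close to one homogeneous polynomial. The pinched points then lie near a Lipschitz graph, and one concludes by induction on $d$.

We replace their frequency by the pair $q_d$, $q_{d-1}$. Smallness of $q_d$ passes to all smaller balls with summable errors, because there is no homogeneous polynomial of degree strictly between $d$ and $d+1$. This way of using a spectral gap in place of monotonicity also appears in \cite{LS,HJ}, and the underlying polynomial approximation is in the spirit of \cite{Ha}. Inside a good ball, we think of $B_\rho(x)$ as pinched if $q_{d-1}(x,\rho)\ge\epsilon$. On pinched balls the top part $H_{x,\rho}$ has a definite relative size, so it changes very little from one scale to the next. This gives effective uniqueness (Theorem \ref{t:unique}).

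We then cover $Y_r(u)$ by the largest balls on which the degree drops. In the main case their radii vary slowly, as in the neck regions of \cite{JN}, and so their projections to a $k$-plane have bounded overlap (Proposition \ref{p:cover}).

The bounds of optimal order need a second induction. We show that when solutions converge to a polynomial $P$, their sets $Y(u)$ can concentrate near a point of order $d$ with multiplicity at most $w(d)$ (Theorem \ref{t:usc}). In the smooth case such bounds come from counting zeros of $u$ on lines or planes \cite{HHL1,HHHN}. We count zeros only for polynomials, and we apply the count on the balls where the degree drops.

\section{Polynomial solutions}\label{s:poly}

By a \emph{polynomial solution} we mean a nonzero polynomial $P$ with $L_0P=0$ for some $L_0=\sum_{|\sigma|=m}A_\sigma\partial^\sigma$ that has constant real coefficients and an injective symbol at every real $\xi\ne0$. The nonzero homogeneous terms in the expansion of $P$ around any point are again polynomial solutions.

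\subsection{Invariant directions}

The \emph{spine} of a homogeneous polynomial $H$ is the subspace $V(H)=\{v\in\R^n:\partial_vH\equiv0\}$.

\begin{lemma}\label{l:spine}
Let $H$ be a homogeneous polynomial solution of degree $d\ge j$. Then $\dim V(H)\le k$. If equality holds, then $Y(H)=V(H)$. If equality holds in the singular case, then $D^{m-1}H$, viewed as a polynomial on $V(H)^\perp\cong\R^2$, has no zero in $\C^2\setminus\{0\}$.
\end{lemma}

\begin{proof}
In the nodal case $H$ is not constant, so $\dim V(H)\le n-1$. If equality holds, then $H=(\xi\cdot x)^dv$, which vanishes exactly on its spine.

In the singular case, suppose that $\dim V(H)\ge n-2$ and choose coordinates in which $H=H(x_1,x_2)$. The vector $U=(\partial_1^{m-1-p}\partial_2^pH)_{0\le p\le m-1}$ is a nonzero homogeneous polynomial of degree $e=d-m+1\ge1$. The coefficient of $\partial_2^m$ in $L_0$ has a left inverse, so the equation expresses $\partial_2^mH$ as a linear function of $\partial_1U$. Hence $\partial_2U=A\,\partial_1U$ for a real square matrix $A$. Expanding in powers of $x_2$, we find
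\[
U(x_1,x_2)=(x_1I+x_2A)^e\,U_0,\qquad U_0=U(1,0)\ne0 .
\]
Any direction of the plane can be taken as the first axis, so $D^{m-1}H$ has no zero in $\R^2\setminus\{0\}$. This shows that $\dim V(H)=n-2$ and $Y(H)=V(H)$.

Finally, suppose that $U(z)=0$, where $z\in\C^2$ is not a multiple of a real vector. Then $U(\bar z)=0$ as well. The polynomials $(z_1+z_2t)^e$ and $(\bar z_1+\bar z_2t)^e$ are coprime, and at $t=A$ both annihilate $U_0$. This forces $U_0=0$, a contradiction.
\end{proof}

\begin{lemma}\label{l:strata}
Let $P$ be a polynomial solution. Then $Y(P)$ is covered by countably many $k$-dimensional submanifolds. At $\cH^k$-almost every point of $Y(P)$, the lowest Taylor term of $P$ has a $k$-dimensional spine. In the singular case, if $\deg P\ge m$, the set $\{D^{m-1}P=0\}$ is also covered by countably many $k$-dimensional submanifolds.
\end{lemma}

\begin{proof}
Let $y$ belong to one of these sets. Let $H_y$ be the first nonzero Taylor term of $P$ at $y$ of degree at least $j$, and let $i$ be its degree. Then $D^{i-1}P(y)=0$, and the kernel of the differential of $D^{i-1}P$ at $y$ is $V(H_y)$. By the implicit function theorem, near $y$ the set $\{D^{i-1}P=0\}$ lies in a submanifold of dimension $\dim V(H_y)$. There are finitely many possible $i$, and $\dim V(H_y)\le k$ by Lemma \ref{l:spine}. The points with $\dim V(H_y)<k$ are therefore covered by countably many submanifolds of lower dimension.
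\end{proof}

\subsection{Volume estimates for polynomial solutions}

Let $\nu$ be the invariant measure on affine $(n-k)$-planes $\Pi$, normalized so that Crofton's formula
\[
\int_Ef\,d\cH^k=\int\sum_{y\in E\cap\Pi}f(y)\,d\nu(\Pi)
\]
holds for $k$-rectifiable sets $E$ and Borel functions $f\ge0$ \cite[3.2.26]{Fe}. For compact $K$, let $\nu[K]$ be the measure of the set of planes that meet $K$. If $K$ is a $k$-dimensional cube, then $\nu[K]=\cH^k(K)$. To a polynomial solution $P$ we associate the measure
\[
\fm_P(K)=\int_{K\cap Y(P)}w(\ord_yP)\,d\cH^k(y).
\]

\begin{proposition}\label{p:bezout}
Let $P$ be a polynomial solution of degree at most $d$, where $d\ge j$. Put $\kappa=1$ in the nodal case. In the singular case, put $\kappa=1$ if the degree $d$ part of $P$ has a $k$-dimensional spine, and $\kappa=2$ otherwise. Then
\[
\fm_P(K)\le\kappa\,w(d)\,\nu[K]\qquad\text{for every compact }K .
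\]
If $P$ is homogeneous, then $\fm_P(\overline B_r)\le\kappa\,w(d)\,v_kr^k$.
\end{proposition}

\begin{proof}
We claim that for $\nu$-almost every $\Pi$,
\begin{equation}\label{e:count}
\sum_{y\in\Pi\cap Y(P)}w(\ord_yP)\le\kappa\,w(d).
\end{equation}
In the nodal case, on almost every line some component of $P$ is not identically zero. This component has at most $d$ zeros counted with multiplicity, and \eqref{e:count} follows.

In the singular case we may assume that $\deg P\ge m$. Let $U$ be the restriction of $D^{m-1}P$ to $\Pi$. Its degree is at most $e=d-m+1$, and $\ord_yU\ge\ord_yP-m+1$. By Lemma \ref{l:strata}, for almost every $\Pi$ the real zero set of $U$ is countable, and hence finite because it is algebraic. Write $U=GW$, where $G$ is the greatest common divisor of the components of $U$ over $\R$, and put $g=\deg G$.

Two generic linear combinations of the components of $W$ are coprime. So B\'ezout's theorem gives
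\[
\sum_y(\ord_yW)^2\le(e-g)^2 .
\]
Next let $F$ be a real irreducible factor of $G$, of degree $f$. It has finitely many real zeros, so its order $f_y$ at each of them is at least $2$. Applying B\'ezout's theorem to $F$ and a nonzero partial derivative of $F$, we get $\sum_yf_y(f_y-1)\le f(f-1)$. Hence $\sum_yf_y^2\le2f^2$. The triangle inequality in $\ell^2$ now yields
\[
\Big(\sum_y(\ord_yU)^2\Big)^{1/2}\le\sqrt2\,g+(e-g).
\]
This proves \eqref{e:count} with $\kappa=2$, and with $\kappa=1$ if $g=0$.

Suppose that the degree $d$ part $H$ of $P$ has a $k$-dimensional spine. Almost every $\Pi$ is transversal to it. By Lemma \ref{l:spine}, the degree $e$ part of $U$ then has no zero in $\C^2\setminus\{0\}$. The top part of $G$ divides each of its components, so $g=0$. This completes the proof of \eqref{e:count}.

The first estimate follows from Crofton's formula, and for $k=0$ so does the second. If $k\ge1$ and $P$ is homogeneous, then $Y(P)$ is a union of lines through the origin. Almost every linear subspace of dimension $n-k+1$ contains finitely many of them. By \eqref{e:count}, applied to a generic affine hyperplane of that subspace, their total weight is at most $\kappa\,w(d)$. The second estimate now follows from Crofton's formula on the sphere \cite[3.2.48]{Fe}.
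\end{proof}

\section{General elliptic systems}\label{s:general}

\subsection{Approximation by polynomials}

The equation enters the proof only through the next lemma. We denote by $L_x$ the principal part of $L$ with its coefficients frozen at $x$.

\begin{lemma}\label{l:decay}
There is $\omega_0>0$, and for each $d\ge0$ there is $C$, such that if $\omega(r)\le\omega_0$ and $0<\theta\le\frac14$, then
\begin{align}
e_d(x,\theta r)&\le C\theta^{d+1}e_d(x,r)+C\theta^{-n/2}\omega(r)\norm u_{x,r},\label{e:decay}\\
r^m\norm{L_xP_{x,r}}_{x,r}&\le Ce_d(x,r)+C\omega(r)\norm u_{x,r}.\label{e:frozen}
\end{align}
\end{lemma}

\begin{proof}
Rescale so that $x=0$, $r=1$ and $\norm u=1$. Write $P=P_{0,1}$, $e=e_d(0,1)$ and $\omega=\omega(1)$. Let $\chi\in C_c^\infty(\R^n)$ be even and equal to $1$ near $0$. Let $E$ be the Fourier multiplier with symbol
\[
(1-\chi(\xi))\big(L_0(i\xi)^*L_0(i\xi)\big)^{-1}L_0(i\xi)^* .
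\]
Then $EL_0=I-\chi(D)$, the operator $E$ maps $H^s$ to $H^{s+m}$, and its kernel is smooth away from the origin. All these bounds are uniform under \eqref{e:coeff}.

The equation reads
\[
L_0u=\sum_{|\beta|\le m-\ell}\partial^\beta f_\beta,\qquad|f_\beta|\le C\omega\sum_{|\alpha|\le\ell}|\partial^\alpha u| .
\]
For small $\omega_0$ we have the usual interior estimate $\norm u_{H^\ell(B_{3/4})}\le C$. It follows from the inequality $\norm\phi_{H^\ell}\le C(\norm{L_0\phi}_{H^{\ell-m}}+\norm\phi_{L^2})$ by localization and absorption, as in \cite{Si}. Fix $\zeta\in C_c^\infty(B_{3/4})$ with $\zeta=1$ on $B_{1/2}$. Then
\[
\norm{\zeta L_0u}_{H^{-m}}\le C\omega,\qquad\norm{\zeta L_0(u-P)}_{H^{-m}}\le Ce .
\]
Thus $\norm{\zeta L_0P}_{H^{-m}}\le C(e+\omega)$. Since $L_0P$ lies in a fixed finite dimensional space, this gives \eqref{e:frozen}.

Now write
\[
\zeta(u-P)=E(\zeta L_0u)-E(\zeta L_0P)+E\big([L_0,\zeta](u-P)\big)+\chi(D)\big(\zeta(u-P)\big).
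\]
The first term has $L^2$ norm at most $C\omega$. Each of the other three is bounded by $C(e+\omega)$ in $C^{d+1}(B_{1/4})$. For the second term this follows from \eqref{e:frozen}. For the third, the commutator term is supported outside $B_{1/2}$ and has $H^{-m}$ norm at most $Ce$. For the fourth it is immediate. Replacing these three terms by their Taylor polynomials of degree $d$, we obtain \eqref{e:decay}.
\end{proof}

\begin{lemma}\label{l:good}
For each $d\ge0$ there are $\delta_0(d)>0$ and $C$ with the following property. Let $B_R(x_0)$ be $(d,\delta)$-good with $\delta\le\delta_0(d)$, let $x\in B_{R/2}(x_0)$, and let $B_r(x)\subset B_R(x_0)$. Then:
\begin{enumerate}
\item[(i)] $\sum_{i\ge0}q_d(x,2^{-i}r)\le C\delta$. In particular, $B_r(x)$ is $(d,C\delta)$-good.
\item[(ii)] $\norm u_{x_0,R}\le C\norm u_{x,R/2}$.
\item[(iii)] $\ord_xu\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
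There is $c=c(n,d)\in(0,1)$ such that $\norm P_{y,s}\ge c(s/t)^d\norm P_{z,t}$ for all $P\in\cP_d$ and all $B_s(y)\subset B_t(z)$. Apply this to $P_{z,t}$. If $q_d(z,t)\le\frac c4(s/t)^{d+n/2}$, we get
\begin{equation}\label{e:compare}
\norm u_{y,s}\ge\frac c2\Big(\frac st\Big)^d\norm u_{z,t},\qquad q_d(y,s)\le\frac2c\Big(\frac ts\Big)^{d+n/2}q_d(z,t).
\end{equation}
This proves (ii). Together with \eqref{e:decay}, it also shows that
\[
q_d(x,\theta t)\le C\theta\,q_d(x,t)+C\theta^{-d-n/2}\omega(t)\qquad\text{whenever }q_d(x,t)\le\tfrac c4\theta^{d+n/2},
\]
where $C$ is independent of $\theta$. Fix $\theta\le\frac14$, a power of $\frac12$, with $C\theta\le\frac12$.

By \eqref{e:compare}, $q_d(x,t)\le C\delta$ for all $t\ge\theta R/2$ such that $B_t(x)\subset B_R(x_0)$. If $\delta_0(d)$ is small, the inequality $q_d(x,\theta t)\le\frac12q_d(x,t)+C\omega(t)$ can be iterated indefinitely from these radii. It gives
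\[
\sum_{i\ge0}q_d(x,\theta^it)\le2q_d(x,t)+C\sum_{i\ge0}\omega(\theta^it)\le C\delta ,
\]
and (i) follows.

For (iii), put $|P|_s=\sum_ps^p\|P^{(p)}\|$, where $P$ is expanded around $x$. Then $|P|_{s/2}\ge2^{-d}|P|_s$. Since $P_{x,s/2}-P_{x,s}$ is the projection of $u-P_{x,s}$ on the smaller ball, we have $|P_{x,s/2}-P_{x,s}|_{s/2}\le Ce_d(x,s)$. Therefore
\[
|P_{x,s/2}|_{s/2}\ge2^{-d}\big(1-Cq_d(x,s)\big)|P_{x,s}|_s .
\]
By (i), the product of the factors $1-Cq_d$ over dyadic radii is positive. Hence $\limsup_{s\to0}s^{-d}\norm u_{x,s}>0$.
\end{proof}

Taking $d=j-1$ in (i) and (iii), we find $\delta_*>0$ such that
\begin{equation}\label{e:empty}
B_R(x_0)\text{ is }(j-1,\delta_*)\text{-good}\quad\Longrightarrow\quad Y_r(u)\cap B_{R/2}(x_0)=\emptyset\ \text{ for }0\le r\le R/2 .
\end{equation}

The hypotheses of the main theorems produce good balls.

\begin{lemma}\label{l:exist}
Let $0<\delta<1$.
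\begin{enumerate}
\item[(i)] Assume \eqref{e:doubling} and put $d=\lfloor\Lambda\rfloor$. There is $R_0>0$, depending also on $\delta,\Lambda$ and $\omega$, such that $B_R(x)$ is $(d,\delta)$-good for all $x\in B_1$ and $R\le R_0$.
\item[(ii)] If $\ord_xu=d<\infty$, then $B_R(x)$ is $(d,\delta)$-good for all sufficiently small $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\theta\le\frac14$ a power of $\frac12$, the estimates \eqref{e:decay} and \eqref{e:doubling} give
\[
q_d(x,\theta r)\le C\theta^{d+1-\Lambda}q_d(x,r)+C\theta^{-\Lambda-n/2}\omega(r)
\]
for small $r$. Choose $\theta$ with $C\theta^{d+1-\Lambda}\le\frac12$. Since $q_d\le1$ and $\omega(r)\to0$, it follows that $q_d(x,r)\to0$ at a uniform rate.

(ii) Suppose that $q_d(x,r)\ge\epsilon>0$ for all small $r$. Then $\norm u_{x,r}\le e_d(x,r)/\epsilon$. For a suitable $\theta$ and all small $r$, \eqref{e:decay} gives $e_d(x,\theta r)\le\theta^{d+1/2}e_d(x,r)$. Hence $\norm u_{x,r}=O(r^{d+1/2})$, which contradicts $\ord_xu=d$. So $\liminf_{r\to0}q_d(x,r)=0$, and we conclude by Lemma \ref{l:good}(i).
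\end{proof}

A \emph{model sequence of degree $d$} is a sequence of solutions $u_i$ on $B_1$ such that $\norm{u_i}=1$ and $B_1$ is $(d,\delta_i)$-good for $u_i$, with $\delta_i\to0$. The systems and their moduli may depend on $i$, but $m,M,N$ and $\lambda$ are fixed. By Lemma \ref{l:good}(i), if $x_i\in B_{1/2}$ and $r_i\le\frac12$, then $T_{x_i,r_i}u_i$ is again a model sequence of degree $d$.

\begin{lemma}\label{l:compact}
A model sequence of degree $d$ has a subsequence that converges in $L^2(B_1)$ to a polynomial solution $P\in\cP_d$. Along this subsequence, if $z_i\in Y_{r_i}(u_i)$ with $r_i\to0$ and $z_i\to z\in B_1$, then $z\in Y(P)$.
\end{lemma}

\begin{proof}
Along a subsequence, the projections of $u_i$ onto $\cP_d$ and the frozen operators converge. The first claim then follows from \eqref{e:frozen}. If $\ord_zP<j$, then the quantity $q_{j-1}(z,s)$ of $P$ tends to $0$ with $s$. So, for a fixed small $s$ and all large $i$, the ball $B_s(z)$ is $(j-1,\delta_*)$-good for $u_i$. This contradicts \eqref{e:empty}.
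\end{proof}

\subsection{Effective uniqueness of the tangent map}

The next theorem is our substitute for the effective uniqueness theorem of \cite{NV}. One polynomial serves for all pinched points and all scales.

\begin{theorem}\label{t:unique}
For $d\ge1$ and $\epsilon>0$ there are $\delta_1>0$ and $C$ such that the following holds. Let $B_1$ be $(d,\delta)$-good with $\delta\le\delta_1$, and put $H=H_{0,1}$. Suppose that $x\in B_{1/2}$, $0<\rho\le\frac12$ and $q_{d-1}(x,\rho)\ge\epsilon$. Then $\norm u\le C\norm H$, and for all $s\in[\rho,\frac12]$,
\begin{align}
\norm{H_{x,s}-H}&\le C\delta\norm H,\label{e:top}\\
\norm{u-H(\cdot-x)}_{x,s}&\le C\Big(\delta+\frac\rho s\Big)s^d\norm H.\label{e:unique}
\end{align}
\end{theorem}

\begin{proof}
By Lemma \ref{l:good}(i) in degree $d-1$, there is $\epsilon'>0$, depending on $\epsilon$, such that no ball $B_t(x)$ with $\rho\le t\le\frac12$ is $(d-1,\epsilon')$-good. If $\delta_1\le\epsilon'$, this means that $q_{d-1}(x,t)>\epsilon'$. On the other hand,
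\[
e_{d-1}(x,t)\le e_d(x,t)+t^d\norm{H_{x,t}},\qquad q_d(x,t)\le C\delta .
\]
For small $\delta_1$ we conclude that
\begin{equation}\label{e:dominant}
\norm u_{x,t}\le Ct^d\norm{H_{x,t}}\qquad\text{for }\rho\le t\le\tfrac12 .
\end{equation}

Let $\rho=t_0<\dots<t_I=\frac12$ list the numbers $\rho$, $s$ and the powers of $\frac12$ in $[\rho,\frac12]$. By Lemma \ref{l:good}(i), $\sum_iq_d(x,t_i)\le C\delta$. The polynomial $P_{x,t_{i-1}}-P_{x,t_i}$ is the projection of $u-P_{x,t_i}$ on $B_{t_{i-1}}(x)$, so its norm on that ball is at most $Ce_d(x,t_i)$. With \eqref{e:dominant}, this gives
\begin{equation}\label{e:increment}
\big\|P^{(p)}_{x,t_{i-1}}-P^{(p)}_{x,t_i}\big\|\le C\,q_d(x,t_i)\,t_i^{d-p}\norm{H_{x,t_i}}\qquad\text{for }0\le p\le d .
\end{equation}
In the same way, using Lemma \ref{l:good}(ii),
\[
\norm{H_{x,1/2}-H}\le Ce_d(0,1)\le C\delta\norm u\le C\delta\norm{H_{x,1/2}} .
\]
Summing \eqref{e:increment} with $p=d$, we obtain \eqref{e:top} at every radius $t_i$. We also obtain $\norm u\le C\norm H$.

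For $p<d$, \eqref{e:dominant} gives $\|P^{(p)}_{x,\rho}\|\le C\rho^{d-p}\norm H$. Summing \eqref{e:increment} from $\rho$ to $s$, we get
\[
s^p\big\|P^{(p)}_{x,s}\big\|\le C\big((\rho/s)^{d-p}+\delta\big)s^d\norm H .
\]
Since also $e_d(x,s)\le C\delta s^d\norm H$, the estimate \eqref{e:unique} follows.
\end{proof}

\subsection{Volume estimates on the effective sets}

For $d\ge1$, define $\epsilon_0=\epsilon_0(d)>0$ by
\[
2\epsilon_0=\min\big\{\dist(H,\cP_{d-1}):\ H\text{ homogeneous of degree }d,\ \norm H=1\big\},
\]
where the distance is taken in the norm $\norm\cdot$.

\begin{proposition}\label{p:cover}
Let $d\ge j$ and $0<\epsilon\le\epsilon_0$. There are $\delta>0$ and $C$ such that, if $B_1$ is $(d,\delta)$-good and $0<r<\frac18$, then there are points $x_a\in B_{1/8}$ and radii $\rho_a\in[r,\frac18]$ with
\[
Y_r(u)\cap B_{1/8}\subset\bigcup_aB_{\rho_a/8}(x_a),\qquad\sum_a\rho_a^k\le C .
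\]
For each $a$, either $\rho_a=r$ or $q_{d-1}(x_a,\rho_a)\le\epsilon$.
\end{proposition}

\begin{proof}
For $x\in Y_r(u)\cap B_{1/8}$, let $\rho_x$ be the largest $s\in[r,\frac18]$ with $q_{d-1}(x,s)\le\epsilon$. If there is no such $s$, put $\rho_x=r$. By continuity in $s$,
\begin{equation}\label{e:pinched}
\rho_x<\tfrac18\quad\Longrightarrow\quad q_{d-1}(x,\rho_x)\ge\epsilon .
\end{equation}
By Vitali's lemma we can choose centers $x_a$, with $\rho_a=\rho_{x_a}$, so that the balls $B_{\rho_a/40}(x_a)$ are disjoint and the balls $B_{\rho_a/8}(x_a)$ cover the set. It remains to bound $\sum\rho_a^k$.

Suppose that no $\delta$ and $C$ work. Then there is a model sequence $u_i$ of degree $d$, with radii $r_i$, for which these sums tend to infinity. We mostly omit the index $i$. By disjointness, only a bounded number of the $\rho_a$ exceed any fixed positive number. We may therefore discard the balls with $\rho_a=\frac18$, and Theorem \ref{t:unique} applies to all the others. By that theorem and Lemma \ref{l:compact}, along a subsequence the polynomials $H=H_{0,1}$ converge to a homogeneous polynomial solution $H_\infty$ of degree $d$. Let $V$ be its spine, and let $\pi$ be the orthogonal projection onto $V$. By Lemma \ref{l:spine}, $\dim V\le k$.

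\paragraph{Almost cone splitting.} We claim that there is $K>4$ such that, for all large $i$,
\begin{equation}\label{e:cone}
|x_a-x_b|\ge K\max(\rho_a,\rho_b)\quad\Longrightarrow\quad|\pi(x_a-x_b)|\ge\tfrac12|x_a-x_b| .
\end{equation}
Put $s=|x_a-x_b|\le\frac14$ and $v=(x_a-x_b)/s$. Apply \eqref{e:unique} on $B_s(x_a)$ and on the larger ball $B_{2s}(x_b)$. Subtracting the two estimates and rescaling, we get
\[
\norm{H(\cdot+v)-H}\le C(\delta_i+K^{-1})\norm H .
\]
A polynomial with period $v$ is invariant in the direction $v$. So $\norm{H_\infty(\cdot+v)-H_\infty}$ has a positive minimum on the compact set of unit vectors with $|\pi v|\le\frac12$. The claim follows for large $K$.

We now discard also the balls with $\rho_a>1/(8K)$.

\paragraph{If $V$ has dimension less than $k$.} Fix a dyadic number $t$ and consider the centers with $t/2<\rho_a\le t$. They are $t/40$-separated. By \eqref{e:cone}, those that project into a given ball of radius $t$ in $V$ are within distance $Kt$ of each other, so there are at most $CK^n$ of them. The total number of such centers is therefore at most $CK^nt^{1-k}$. Summing over $t$, we get $\sum\rho_a^k\le CK^n$, a contradiction.

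\paragraph{If $V$ has dimension $k$.} We claim that there is $K'$ such that, for all large $i$,
\begin{equation}\label{e:slow}
|x_a-x_b|\le K\rho_a\quad\Longrightarrow\quad\rho_b\ge\rho_a/K' .
\end{equation}
Otherwise, along a subsequence, there are pairs with $|x_a-x_b|\le K\rho_a$ and $\rho_b/\rho_a\to0$. Put $s=4K\rho_a\le\frac12$. By \eqref{e:unique}, the model sequence $T_{x_b,s}u_i$ converges to $H_\infty/\norm{H_\infty}$. We may assume that $(x_a-x_b)/s\to z$, where $|z|\le\frac14$. Since $x_a\in Y_{r_i}(u_i)$ and $r_i/s\le\rho_b/s\to0$, Lemma \ref{l:compact} gives $z\in Y(H_\infty)$. By Lemma \ref{l:spine}, this means that $z\in V$.

It follows that $T_{x_a,\rho_a}u_i$ also converges to $H_\infty/\norm{H_\infty}$. So $q_{d-1}(x_a,\rho_a)>\epsilon_0$ for large $i$. But $\rho_a>\rho_b\ge r_i$, and hence $q_{d-1}(x_a,\rho_a)\le\epsilon$ by the definition of $\rho_a$. This contradiction proves \eqref{e:slow}.

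Consider the discs $D_a=V\cap B_{\rho_a}(\pi x_a)$. Suppose that $D_a$ meets $D_b$ and $\rho_b\le\rho_a$. Then $|x_a-x_b|\le K\rho_a$ by \eqref{e:cone}, and so $\rho_b\ge\rho_a/K'$ by \eqref{e:slow}. By disjointness, each point of $V$ lies in at most $C(KK')^n$ discs. All the discs lie in $V\cap B_1$. Hence $\sum\rho_a^k\le C(KK')^n$, which is again a contradiction.
\end{proof}

\begin{theorem}\label{t:cover}
For every $d\ge0$ there are $\delta_2(d)>0$ and $C(d)$ with the following property. If $B_R(x_0)$ is $(d,\delta_2(d))$-good and $0<r\le R$, then $Y_r(u)\cap B_{R/8}(x_0)$ can be covered by at most $C(d)(R/r)^k$ balls of radius $r$. In particular,
\[
\cH^k\big(Y(u)\cap B_{R/8}(x_0)\big)\le CR^k .
\]
\end{theorem}

\begin{proof}
Rescale so that the ball is $B_1$. We may assume that $r<\frac18$. For $d\le j-1$ the set is empty by \eqref{e:empty}. For $d\ge j$ we argue by induction. Apply Proposition \ref{p:cover} with $\epsilon=\min(\epsilon_0,\delta_2(d-1))$, and let $\delta_2(d)$ be the smaller of $\epsilon$ and the resulting $\delta$.

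If $\rho_a=r$, then one ball of radius $r$ covers $B_{\rho_a/8}(x_a)$. Otherwise $B_{\rho_a}(x_a)$ is $(d-1,\delta_2(d-1))$-good, and $C(d-1)(\rho_a/r)^k$ balls of radius $r$ cover $Y_r(u)\cap B_{\rho_a/8}(x_a)$. Summing over $a$ completes the induction.
\end{proof}

\section{Optimal estimates on small balls}\label{s:optimal}

\subsection{Upper semicontinuity of the measure}

\begin{theorem}\label{t:usc}
Let $u_i$ be a model sequence, of any degree, that converges to $P$. Then for every compact $K\subset B_{1/2}$,
\begin{equation}\label{e:usc}
\limsup_{i\to\infty}\cH^k\big(Y(u_i)\cap K\big)\le\fm_P(K).
\end{equation}
\end{theorem}

We prove the following two statements together, by induction on $d$.
\begin{itemize}
\item[$(A_d)$] The inequality \eqref{e:usc} holds whenever $\ord_yP\le d$ for all $y\in K$.
\item[$(B_d)$] Suppose that a model sequence $u_i$ of degree $d\ge j$ converges to a homogeneous polynomial $H_\infty$ of degree $d$ whose spine $V$ has dimension $k$. Then
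\[
\limsup_{i\to\infty}\cH^k\big(Y(u_i)\cap B_{1/4}\big)\le w(d)\,\cH^k(V\cap B_{1/4}).
\]
\end{itemize}
The statement $(A_{j-1})$ holds because, by Lemma \ref{l:compact}, $Y(u_i)\cap K$ is then empty for large $i$. The theorem is $(A_d)$ with $d=\deg P$. So it suffices to prove the next two lemmas.

\begin{lemma}
The statements $(B_j),\dots,(B_d)$ imply $(A_d)$.
\end{lemma}

\begin{proof}
Let $\mu_i$ be the restriction of $\cH^k$ to $Y(u_i)$. By Lemma \ref{l:good}(i) and Theorem \ref{t:cover}, we have $\mu_i(B_s(y))\le Cs^k$ for $y\in B_{1/2}$, $s\le\frac1{16}$ and large $i$. Pass to a subsequence that attains the upper limit in \eqref{e:usc} and converges weakly on $B_{1/2}$ to a measure $\mu$. This measure satisfies the same upper bound, and by Lemma \ref{l:compact} it is supported in $Y(P)$. Hence $\mu$ has a bounded density $\vartheta$ with respect to $\cH^k$ restricted to $Y(P)$.

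The set $Y(P)$ is rectifiable and has locally finite measure, by Lemma \ref{l:strata} and Proposition \ref{p:bezout}. So at $\cH^k$-almost every $y\in Y(P)\cap K$ we have
\[
\vartheta(y)=\lim_{s\to0}\frac{\mu(B_s(y))}{v_ks^k},
\]
and the lowest Taylor term $H_y$ of $P$ has a $k$-dimensional spine. Fix such a point and put $d'=\ord_yP\le d$.

Take $s_p\to0$. For each $p$, choose $i_p\ge p$ so large that
\[
\norm{T_{y,s_p}u_{i_p}-T_{y,s_p}P}\le\frac1p,\qquad\mu_{i_p}\big(B_{s_p/4}(y)\big)\ge\mu\big(B_{s_p/4}(y)\big)-\frac{s_p^k}p .
\]
Then $T_{y,s_p}u_{i_p}$ is a model sequence of degree $d'$, and it converges to $H_y/\norm{H_y}$. By $(B_{d'})$ we get $\vartheta(y)\le w(d')$. Therefore $\limsup_i\mu_i(K)\le\mu(K)\le\fm_P(K)$.
\end{proof}

\begin{lemma}
For $d\ge j$, the statement $(A_{d-1})$ implies $(B_d)$.
\end{lemma}

\begin{proof}
Write $x=(x',x'')\in V\times V^\perp$ and $\pi x=x'$. Put $X_i=Y(u_i)\cap B_{1/4}$ and $A=8n$, and fix $0<\tau\le\frac18$. Tile $V$ by half open cubes of side $\tau/A$. Those that meet $B_{1/4}$ are called initial, and we subdivide them dyadically. The center and side of a cube $Q$ are denoted by $c_Q$ and $s_Q$. When $k=0$, a cube is the point $V$ together with a length $s_Q$, and it has one child, of half that length.

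\paragraph{Flat cubes.} Let $0<\eta\le\epsilon_0$. We call $Q$ \emph{flat} for $u_i$ if there is a point $x_Q=(c_Q,t_Q)\in B_{1/2}$ such that
\begin{equation}\label{e:flat}
\norm{T_{x_Q,As_Q}u_i-H_\infty}<\eta,\qquad X_i\cap\pi^{-1}(Q)\subset B_{As_Q/4}(x_Q).
\end{equation}
Recall that $Y(H_\infty)=V$. By Lemma \ref{l:compact}, we can fix $\eta$ so small that, for all large $i$, every flat cube satisfies
\begin{equation}\label{e:slab}
Y(u_i)\cap B_{As_Q/2}(x_Q)\subset\{|x''-t_Q|\le\tau s_Q\}.
\end{equation}
By the same lemma, all initial cubes are flat for large $i$, with $t_Q=0$.

Call $Q$ a \emph{stopping cube} if it is not flat but all its ancestors are. The stopping cubes are disjoint. If $Q$ is a stopping cube with parent $\hat Q$, then \eqref{e:flat} and \eqref{e:slab} give
\begin{equation}\label{e:box}
X_i\cap\pi^{-1}(Q)\subset K_Q:=\overline Q\times\{|x''-t_{\hat Q}|\le2\tau s_Q\}.
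\end{equation}
By scaling, $\nu[K_Q]=\beta(\tau)s_Q^k$ for a number $\beta(\tau)$ that decreases to $1$ as $\tau\to0$.

\paragraph{Estimate over stopping cubes.} We claim that for all large $i$, every stopping cube satisfies
\begin{equation}\label{e:stop}
\cH^k\big(X_i\cap\pi^{-1}(Q)\big)\le\big(w(d)\beta(\tau)+\tau\big)s_Q^k .
\end{equation}
Suppose that, along a subsequence, there are stopping cubes $Q=Q_i$ for which this fails. Blow up on the ball of the parent, that is, consider the model sequence $\tilde u_i=T_{x_{\hat Q},As_{\hat Q}}u_i$. We may assume that it converges to a polynomial solution $P\in\cP_d$. We may also assume that, in the rescaled coordinates, $K_Q$ is a fixed box $K\subset B_{1/2}$, since there are only $2^k$ possible boxes.

By \eqref{e:flat} we have $q_{d-1}(x_{\hat Q},As_{\hat Q})\ge\epsilon_0$. So the degree $d$ part of $P$ is not zero, and Theorem \ref{t:unique} applies to $u_i$ on these balls. The polynomials $H_{0,1}$ of $u_i$ converge to $H_\infty$. Hence \eqref{e:top} shows that the degree $d$ part of $P$ equals $cH_\infty$ for some $c>0$.

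We show next that $P$ has no point of order $d$ in $K$. If $y$ were such a point, then $P=cH_\infty(\cdot-y)$, which is invariant along $V$. Let $x_Q$ be the point of $K_Q$ that lies over $c_Q$ and has height $y''$ in the rescaled coordinates. Then $B_{As_Q}(x_Q)\subset B_{As_{\hat Q}}(x_{\hat Q})$, and $T_{x_Q,As_Q}u_i\to H_\infty$. The diameter of $K_Q$ is less than $As_Q/4$, so \eqref{e:box} gives the second condition in \eqref{e:flat}. Also $x_Q\in B_{1/2}$, because $K_Q$ meets $X_i$. Thus $Q$ would be flat for large $i$, which it is not.

We can therefore apply $(A_{d-1})$ to $\tilde u_i$ and $K$. Together with Proposition \ref{p:bezout}, in which now $\kappa=1$, it gives
\[
\limsup_{i\to\infty}\cH^k\big(Y(\tilde u_i)\cap K\big)\le\fm_P(K)\le w(d)\,\nu[K] .
\]
Scaling back, we contradict the choice of $Q_i$. This proves \eqref{e:stop}.

\paragraph{Estimate over the remaining set.} Let $x\ne y$ be points of $X_i$ that lie over the same initial cube and over no stopping cube. All the cubes $Q$ that contain $x'$ are flat, and they satisfy $x\in B_{As_Q/4}(x_Q)$. The condition $y\in B_{As_Q/2}(x_Q)$ holds for the initial one and fails for the very small ones. Choose $Q\ni x'$ for which it holds, such that it fails for the child of $Q$ that contains $x'$. Then $|x-y|\ge As_Q/8\ge s_Q$, and \eqref{e:slab} gives
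\[
|x''-y''|\le2\tau s_Q\le2\tau|x-y| .
\]
So $\pi$ is injective on this set of points, and its inverse is $(1-2\tau)^{-1}$-Lipschitz. The measure of the set is therefore at most $(1-2\tau)^{-k}$ times the measure of the part of the initial cube that lies in no stopping cube.

Adding this estimate to \eqref{e:stop}, we obtain for large $i$
\[
\cH^k(X_i)\le\max\big\{w(d)\beta(\tau)+\tau,\ (1-2\tau)^{-k}\big\}\sum_{Q\text{ initial}}s_Q^k .
\]
As $\tau\to0$, the sum tends to $\cH^k(V\cap B_{1/4})$. Since $w(d)\ge1$, this proves $(B_d)$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{t:singular} and \ref{t:nodal}]
Put $d=\lfloor\Lambda\rfloor$. By Lemma \ref{l:exist}(i), there is $R_0>0$ such that every ball $B_{R_0}(x)$ with $x\in B_1$ is $(d,\delta_2(d))$-good. Cover $B_{3/4}$ by a bounded number of balls $B_{R_0/8}(x)$ and apply Theorem \ref{t:cover} to each of them. For $r\le R_0$, the set $Y_r(u)\cap B_{3/4}$ is then covered by $Cr^{-k}$ balls of radius $r$. This proves \eqref{e:mink_sing} and \eqref{e:mink_nod}, which are trivial for $r>R_0$.

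For the remaining estimates we may assume that $d\ge j$, since otherwise $Y(u)\cap B_1$ is empty by Lemma \ref{l:good}(iii). Let $u_i$ be any solutions that satisfy the hypotheses with the same constants, let $x_i\in B_{1/2}$, and let $r_i\to0$. By Lemma \ref{l:exist}(i), $T_{x_i,4r_i}u_i$ is a model sequence of degree $d$. Lemma \ref{l:compact}, Theorem \ref{t:usc} and Proposition \ref{p:bezout} give
\[
\limsup_{i\to\infty}r_i^{-k}\,\cH^k\big(Y(u_i)\cap B_{r_i}(x_i)\big)\le2\,w(d)\,\nu[\overline B_1]\le2\,\nu[\overline B_1]\,\Lambda^{n-k}.
\]
Hence \eqref{e:haus_sing} and \eqref{e:haus_nod} hold for some $r_0>0$, with $C(n)=3\nu[\overline B_1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
By Lemma \ref{l:exist}(ii), the ball $B_{16R}(x_0)$ is $(d,\delta_2(d))$-good for small $R$. The Minkowski estimates follow from Theorem \ref{t:cover}.

If $d<j$, then $Y(u)$ avoids a neighborhood of $x_0$ by Lemma \ref{l:good}(iii), and the density is zero. Suppose that $d\ge j$. By Lemma \ref{l:good}(iii) in degree $d-1$, we have $q_{d-1}(x_0,\rho)>\delta_0(d-1)$ for all small $\rho$. Apply Theorem \ref{t:unique} on smaller and smaller balls around $x_0$, each time letting $\rho\to0$. It shows that every limit of $T_{x_0,r}u$ as $r\to0$ is homogeneous of degree $d$.

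Now take $r_i\to0$ such that $T_{x_0,4r_i}u$ converges, and call the limit $P$. By Theorem \ref{t:usc} and the last part of Proposition \ref{p:bezout},
\[
\limsup_{i\to\infty}r_i^{-k}\,\cH^k\big(Y(u)\cap B_{r_i}(x_0)\big)\le4^k\,\fm_P(\overline B_{1/4})\le\kappa\,w(d)\,v_k .
\]
Every sequence of radii tending to $0$ has such a subsequence. Since $\kappa=1$ in the nodal case and $\kappa\le2$ in the singular case, both density bounds follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} C.~B\"ar, \emph{Zero sets of solutions to semilinear elliptic systems of first order}, Invent. Math. \textbf{138} (1999), 183--202.

\bibitem{Fe} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GL} N.~Garofalo and F.-H.~Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. \textbf{35} (1986), 245--268.

\bibitem{Ha} Q.~Han, \emph{Schauder estimates for elliptic operators with applications to nodal sets}, J. Geom. Anal. \textbf{10} (2000), 455--480.

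\bibitem{HHL1} Q.~Han, R.~Hardt and F.-H.~Lin, \emph{Geometric measure of singular sets of elliptic equations}, Comm. Pure Appl. Math. \textbf{51} (1998), 1425--1443.

\bibitem{HHL2} Q.~Han, R.~Hardt and F.-H.~Lin, \emph{Singular sets of higher order elliptic equations}, Comm. Partial Differential Equations \textbf{28} (2003), 2045--2063.

\bibitem{HHHN} R.~Hardt, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and N.~Nadirashvili, \emph{Critical sets of solutions to elliptic equations}, J. Differential Geom. \textbf{51} (1999), 359--373.

\bibitem{HS} R.~Hardt and L.~Simon, \emph{Nodal sets for solutions of elliptic equations}, J. Differential Geom. \textbf{30} (1989), 505--522.

\bibitem{HJ} Y.~Huang and W.~Jiang, \emph{Volume estimates for singular sets and critical sets of elliptic equations with H\"older coefficients}, preprint, 2023.

\bibitem{JN} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021), 107--222.

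\bibitem{JW} W.~Jiang and J.~Wang, \emph{Geometric sets of elliptic equations with Dini coefficients}, arXiv:2609.17224.

\bibitem{LNUW} C.-L.~Lin, G.~Nakamura, G.~Uhlmann and J.-N.~Wang, \emph{Quantitative strong unique continuation for the Lam\'e system with less regular coefficients}, Methods Appl. Anal. \textbf{18} (2011), 85--92.

\bibitem{Lin} F.-H.~Lin, \emph{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. \textbf{44} (1991), 287--308.

\bibitem{LS} F.-H.~Lin and Z.~Shen, \emph{Critical sets of solutions of elliptic equations in periodic homogenization}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{NV} A.~Naber and D.~Valtorta, \emph{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math. \textbf{70} (2017), 1835--1897.

\bibitem{OAI} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, September 2026.

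\bibitem{Pl} A.~Pli\'s, \emph{A smooth linear elliptic differential equation without any solution in a sphere}, Comm. Pure Appl. Math. \textbf{14} (1961), 599--617.

\bibitem{Sharp} \emph{Sharp upper bounds for critical sets of harmonic functions}, arXiv:2612.11442.

\bibitem{SZ} Z.~Shen and J.~Zhuge, \emph{A near-quadratic bound for critical sets of harmonic functions}, arXiv:2611.29500.

\bibitem{Si} L.~Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997), 391--407.

\end{thebibliography}

\end{document}
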